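\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{eg}[thm]{Example}
\newtheorem{qes}[thm]{Question}

\newcommand{\M}[1]{\overline{\mathrm{M}}_{0,#1}}
\newcommand{\Mg}{\overline{\mathrm{M}}_{g,n}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\Bd}{\mathrm{Bd}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
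\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\title[Coinvariant Divisors Do Not Generate the Nef Cone]{Coinvariant Divisors Do Not Generate\\ the Nef Cone of $\overline{\mathrm{M}}_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $n\ge 12$ the coinvariant (conformal block) divisors, taken over all simple Lie algebras, levels and weights, do not generate the nef cone of $\M{n}$, even after passing to the closure. This answers a question of Fakhruddin. The obstruction is a family of linear inequalities, independent of the representation theoretic data, which we obtain by comparing eigenvalues of Casimir operators with orders of vanishing along the boundary. The same method shows that, for every $n$, coinvariant divisors define only finitely many contractions of $\M{n}$.
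\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem about the moduli space $\M{n}$ of stable $n$-pointed rational curves is to describe its nef cone and its contractions. Two descriptions of the nef cone have been proposed. The F-conjecture describes it by inequalities. It holds for $n\le 8$ \cite{KM13,FM25}, but Alexeev recently disproved it for very large $n$ \cite{Ale26}.

The other proposal describes it by generators. A simple Lie algebra, a level and $n$ weights of that level determine a vector bundle of coinvariants on $\M{n}$ \cite{TUY89}, whose first Chern class is called a coinvariant divisor. Fakhruddin proved that these divisors are base point free, and asked the following.

\begin{qes}[{\cite[Question 7.2]{Fak12}}]\label{qes:fak}
Do the coinvariant divisors of all simple Lie algebras and all levels generate the nef cone of $\M{n}$?
\end{qes}

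The answer is yes for $n\le 5$ \cite{Fak12}. For larger $n$, these divisors are known to span many extremal rays \cite{AGSS12,AGS14} and to recover GIT models of $\M{n}$ \cite{GG12}. Choi \cite{Cho24} showed that they generate the integral Picard group, and used them to realize every face of the relative cone of curves of Knudsen's construction by a projective contraction. Limitations are known for special families: the divisors of $\mathfrak{sl}_2$ miss some extremal rays for $n=6$ \cite{Swi11}, and those of type A and level $1$ span a polyhedral cone \cite{GG12} of effective sums of boundary divisors \cite{Fe13}. These results rest on explicit fusion rules, and do not apply when the Lie algebra and the level are arbitrary. The failure of the F-conjecture does not decide Question~\ref{qes:fak} either, as the question concerns nef rather than F-nef divisors.

Let $\CB_n\subseteq\Nef(\M{n})$ be the \emph{closure} of the convex cone generated by all coinvariant divisors. We answer Question~\ref{qes:fak} in the negative, in a strong form.

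\begin{thm}\label{thm:nef}
If $n\ge 12$, then $\CB_n\ne\Nef(\M{n})$. More precisely, the pullback of Pixton's base point free divisor $D_\cP$ along a projection $\M{n}\to\M{12}$ does not lie in $\CB_n$. In particular, a nonempty open set of ample classes lies outside $\CB_n$.
\end{thm}

The divisor $D_\cP$, recalled in Section~\ref{subsec:pixton}, was found in \cite{Pix13} as an example of a nef class outside the cone $\Bd_n$ of effective sums of boundary divisors. Fedorchuk \cite{Fe13} asked whether every coinvariant divisor lies in $\Bd_n$. We prove this up to an error controlled by the degree on any one boundary divisor, and this is enough to exclude $D_\cP$.

\begin{thm}\label{thm:bd}
Let $n\ge5$, let $H$ be a very ample class on $\M{n}$, let $\Delta_I$ be a boundary divisor, and put $\Gamma_I=H^{n-5}\cdot\delta_I$. Then every $D\in\CB_n$ satisfies
\[
D+5\,(D\cdot\Gamma_I)\,\delta\in\Bd_n,
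\]
where $\delta$ is the total boundary class. In particular, a class in $\CB_n$ that is numerically trivial on some boundary divisor is an effective sum of boundary divisors.
\end{thm}

The main tool is the following property of coinvariant divisors, whose statement makes no reference to the Lie algebra, the level or the weights.

\begin{thm}\label{thm:key}
Let $\D$ be a coinvariant divisor on $\M{n}$ and let $y\in\M{n}$ be any point. There are real numbers $b_J$ and global sections $s_J$ of $\D$, indexed by the boundary divisors $\Delta_J$, such that
\[
\D=\sum_J b_J\,\delta_J,\qquad s_J(y)\ne0,\qquad \ord_{\Delta_J}s_J\ge|b_J|.
\]
\end{thm}

To find the $b_J$, we view the determinant of the space of conformal blocks at $y$ as a line in a fixed Hermitian vector space. On this space there is a Casimir operator $C_J$ for each boundary divisor. Up to a shift, $b_J$ is the average value of $C_J$ on the line. The sections $s_J$ come from eigenvectors of $C_J$, and the sewing theorem bounds their orders of vanishing from below.

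Theorem~\ref{thm:key} also constrains the contractions defined by coinvariant divisors, for every $n$.

\begin{thm}\label{thm:curve}
Let $Z\subseteq\M{n}$ be a connected curve. If $D\in\CB_n$ and $D\cdot Z=0$, then $D$ is a real linear combination of boundary divisors disjoint from $Z$.
\end{thm}

\begin{cor}\label{cor:finite}
For $D\in\CB_n$, whether $D$ has degree zero on an irreducible curve depends only on the set of boundary divisors that the curve meets. Consequently, the semiample classes in $\CB_n$, among them all sums of coinvariant divisors, define only finitely many contractions of $\M{n}$.
\end{cor}

Finiteness was previously known for type A and level $1$, by \cite{GG12}. Finally, the obstruction persists in every genus.

\begin{cor}\label{cor:genus}
Let $g\ge1$ and $n\ge12$. The closed convex cone generated by the coinvariant divisors on $\Mg$ together with $\pm\lambda$ and $\pm\delta_{\mathrm{irr}}$ does not contain the ample cone.
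\end{cor}

We do not settle Question~\ref{qes:fak} for $6\le n\le 11$, nor Fedorchuk's question in full; see Section~\ref{sec:discussion}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the results we quote on boundary divisors, coinvariant divisors and Pixton's divisor. Theorem~\ref{thm:key} is proved in Section~\ref{sec:casimir}. In Section~\ref{sec:cons} we deduce the other statements, with no further representation theory beyond factorization. Section~\ref{sec:discussion} discusses the remaining questions.

\subsection{Notation}
We work over $\C$ and assume $n\ge4$. Divisor classes are taken in $\Pic(\M{n})_\R$, and we use the same symbol for a line bundle and its class. A \emph{contraction} is a surjective morphism with connected fibers onto a normal projective variety.

Put $[n]=\{1,\dots,n\}$. Let $\cB$ be the set of unordered partitions $[n]=J\sqcup J^c$ with $|J|,|J^c|\ge2$; we name a partition by either of its sides. For $J\in\cB$, the boundary divisor is $\Delta_J$ and its class is $\delta_J$. Thus $\delta=\sum_{J\in\cB}\delta_J$, and $\Bd_n$ is the polyhedral cone generated by the $\delta_J$. For a nonzero section $s$ of a line bundle, $\ord_{\Delta_J}s$ is its order of vanishing along $\Delta_J$, and $\mult_xs$ is its multiplicity at a point $x$. For an irreducible curve $\Gamma$ we put $\mult_\Gamma s=\min_{x\in\Gamma}\mult_xs$.

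\section{Preliminaries}\label{sec:prelim}

\subsection{Boundary divisors and F-curves}
We use the following standard facts \cite{Ke92,KM13}; see also \cite[Section 1]{Pix13}. The boundary has simple normal crossings. Two divisors $\Delta_I$ and $\Delta_J$ are disjoint if and only if the four sets
\begin{equation}\label{eqn:parts}
P_1=I\cap J,\qquad P_2=I\cap J^c,\qquad P_3=I^c\cap J,\qquad P_4=I^c\cap J^c
\end{equation}
are all nonempty. For $i\ne j$ we have
\begin{equation}\label{eqn:psi}
\psi_i+\psi_j=\sum_{J\in\cB\text{ separating }i\text{ from }j}\delta_J.
\end{equation}

An \textbf{F-curve} is a one-dimensional boundary stratum. It is isomorphic to $\mathbb{P}^1$ and is the transversal intersection of $n-4$ boundary divisors. The classes of F-curves span the space of curve classes. Each F-curve $F=F(P_1,P_2,P_3,P_4)$ determines a partition of $[n]$ into four nonempty parts, every such partition occurs, and
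\begin{equation}\label{eqn:Fcurve}
F\cdot\delta_J=\begin{cases}1&\text{if }J\text{ is a union of two parts},\\ -1&\text{if }J\text{ or }J^c\text{ is a part},\\ 0&\text{otherwise}.\end{cases}
\end{equation}
The three divisors in the first case do not contain $F$.

\subsection{Coinvariant divisors}\label{subsec:coinv}
Let $\g$ be a simple Lie algebra with highest root $\theta$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$. Normalize the invariant form by $(\theta,\theta)=2$, so that $(\rho,\theta)=h^\vee-1$. Fix a level $l\ge1$ and put $\kappa=l+h^\vee$. For any dominant weight $\mu$, let $V_\mu$ be the irreducible $\g$-module of highest weight $\mu$, let $\mu^*$ be the highest weight of its dual, and put
\[
h_\mu=\frac{|\mu+\rho|^2-|\rho|^2}{2\kappa}=h_{\mu^*}.
\]
Let $P_l$ be the set of dominant weights with $(\mu,\theta)\le l$. For $\mu\in P_l$, the integrable level $l$ module of the affine Lie algebra $\hat\g$ is graded by finite-dimensional $\g$-modules:
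\[
W^\mu=\bigoplus_{d\ge0}W^\mu(d),\qquad W^\mu(0)=V_\mu.
\]

Given $\lambda_1,\dots,\lambda_n\in P_l$, let $\V=\V(\lambda_1,\dots,\lambda_n)$ be the \textbf{sheaf of coinvariants} on $\M{n}$ \cite{TUY89,Fak12}. It is a vector bundle, say of rank $r$, and $\D=\det\V$ is the \textbf{coinvariant divisor}. A fiber of $\V^\vee$ is a space of \textbf{conformal blocks}: linear forms on $\bigotimes_iW^{\lambda_i}$ that are invariant under the $\g$-valued functions regular away from the marked points. In particular, such forms are $\g$-invariant. Put
\[
\cA=\mathrm{Hom}_\g(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n},\C).
\]

\begin{thm}[{\cite[Lemma 2.5]{Fak12}}]\label{thm:gg}
Restriction to $\bigotimes_iW^{\lambda_i}(0)$ realizes $\V^\vee$ as a subbundle of the trivial bundle $\cA\otimes\cO$ on $\M{n}$.
\end{thm}

For $J\in\cB$, write $\lambda_J=(\lambda_i)_{i\in J}$ and
\[
e_J=\sum_{\mu\in P_l}h_\mu\cdot\rank\V(\lambda_J,\mu)\cdot\rank\V(\mu^*,\lambda_{J^c}).
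\]

\begin{thm}[{\cite[Section 3]{Fak12}, in the form of \cite{MOP15}}]\label{thm:c1}
We have
\[
\D=r\sum_{i=1}^nh_{\lambda_i}\psi_i-\sum_{J\in\cB}e_J\,\delta_J.
\]
\end{thm}

We also need the description of $\V^\vee$ near the boundary. Let $C'\cup C''$ be a stable curve with one node, where $C'$ carries the points of $J$ and $C''$ those of $J^c$. Choose formal coordinates $\xi,\eta$ on the two branches at the node. The smoothing $\xi\eta=q$ defines an arc $\sigma:\Spec\C[\![q]\!]\to\M{n}$ transversal to $\Delta_J$. For $\mu\in P_l$, let $\{u_{d,k}\}_k$ and $\{u^{d,k}\}_k$ be dual bases of $W^\mu(d)$ and $W^{\mu^*}(d)$ under the natural pairing.

\begin{thm}[{Sewing, \cite[Section 6.2]{TUY89}, \cite[Theorem 8.5.1]{DGT24}}]\label{thm:sewing}
The $\C[\![q]\!]$-module $\sigma^*\V^\vee$ has a basis consisting of the forms
\[
\Phi(v'\otimes v'')=\sum_{d\ge0}q^d\sum_k\varphi'(v'\otimes u_{d,k})\,\varphi''(u^{d,k}\otimes v'').
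\]
Here $\mu$ runs over $P_l$, while $\varphi'$ and $\varphi''$ run over bases of the conformal blocks on $C'$ and $C''$ with weights $(\lambda_J,\mu)$ and $(\mu^*,\lambda_{J^c})$.
\end{thm}

Lastly, we use a consequence of the factorization theorem \cite[Theorem 6.2.6]{TUY89}. Let $\iota:\M{m}\to\Mg$ attach a fixed pointed curve at the last marked point. Then the pullback of a sheaf of coinvariants is a direct sum of sheaves of coinvariants on $\M{m}$. Hence
\begin{equation}\label{eqn:restrict}
\iota^*\D\in\CB_m\quad\text{for every coinvariant divisor }\D\text{ on }\Mg.
\end{equation}

\subsection{Pixton's divisor}\label{subsec:pixton}
Let $\cP$ be the biplane on $[11]$ whose eleven blocks are the translates of $\{1,3,4,5,9\}$ modulo $11$. On $\M{12}$, put
\[
D_0=5\psi_{12}-\sum_{\substack{S\subseteq[11]\\ 1\le|S|\le4}}(5-|S|)\,\delta_{S\cup\{12\}},\qquad
D_\cP=D_0-\sum_{B\in\cP}\Bigl(\delta_B+\sum_{i\in[12]\setminus B}\delta_{B\cup\{i\}}\Bigr).
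\]

\begin{thm}[{\cite[Sections 2 and 3]{Pix13}}]\label{thm:pixton}
\leavevmode
\begin{enumerate}
\item $D_\cP$ is base point free and spans an extremal ray of $\Nef(\M{12})$.
\item There is a class $C_\cP$ of real $1$-cycles with $C_\cP\cdot\delta_B=1$ for $B\in\cP$ and degree $0$ on every other boundary divisor. It satisfies $D_0\cdot C_\cP=10$, and hence $D_\cP\cdot C_\cP=-1$.
\item $D_0$ has degree zero on every F-curve having a part with at least $6$ elements.
\end{enumerate}
\end{thm}

Pixton verified (1) by computer. We add one observation.

\begin{lem}\label{lem:trivial}
There is a boundary divisor $\Delta_I\subseteq\M{12}$ on which $D_\cP$ is numerically trivial.
\end{lem}

\begin{proof}
There are $462$ partitions of $[12]$ into two sets of size $6$, and at most $11\cdot7=77$ of them have a side containing a block. Choose $I$ among the others. Then $\Delta_I$ is disjoint from every $\Delta_B$ and every $\Delta_{B\cup\{i\}}$, so $D_\cP$ and $D_0$ have the same restriction to $\Delta_I$. The curve classes of $\Delta_I\simeq\M{7}\times\M{7}$ are spanned by F-curves, each of which has a part containing $I$ or $I^c$. Now apply Theorem~\ref{thm:pixton}(3).
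\end{proof}

\section{Boundary Expressions via Casimir Operators}\label{sec:casimir}

In this section we prove Theorem~\ref{thm:key}. We keep the notation of Section~\ref{subsec:coinv}. We may assume $r>0$, since otherwise $\D$ is trivial.

\subsection{Casimir operators}\label{subsec:casimir}
Choose a compact form $\mathfrak{k}$ of $\g$ and $\mathfrak{k}$-invariant Hermitian products on the $V_{\lambda_i}$. These induce Hermitian products on $\bigotimes_iV_{\lambda_i}^*$, on its subspace $\cA$, and on
\[
U=\textstyle\bigwedge^r\cA.
\]
We take them to be linear in the first variable. Let $\{X_a\}$ be an orthonormal basis of $\sqrt{-1}\,\mathfrak{k}$, and let $X_a^{(i)}$ be the self-adjoint operator by which $X_a$ acts on the $i$th factor of $\bigotimes_iV_{\lambda_i}^*$. For $J\subseteq[n]$ and $i\ne j$, put
\[
C_J=\frac1{2\kappa}\sum_a\Bigl(\sum_{i\in J}X_a^{(i)}\Bigr)^2,\qquad
\Omega_{ij}=-\frac1{2\kappa}\sum_aX_a^{(i)}X_a^{(j)}.
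\]
These operators are self-adjoint and commute with $\g$, so they preserve $\cA$. Up to normalization, the $\Omega_{ij}$ are the residues of the Knizhnik--Zamolodchikov connection, although we will not use the connection itself.

Write $V_J=\bigotimes_{i\in J}V_{\lambda_i}$. Then $\cA=\bigoplus_\nu\cA_{J,\nu}$, where $\cA_{J,\nu}$ consists of the forms on $V_J\otimes V_{J^c}$ that factor through the projection of $V_J$ onto its $V_\nu$-isotypic component. The operator $C_J$ acts on $\cA_{J,\nu}$ as the scalar $h_\nu$. Since $\sum_{i=1}^nX_a^{(i)}$ annihilates $\cA$, we have
\begin{equation}\label{eqn:cut}
C_J=\sum_{i\in J,\ j\notin J}\Omega_{ij}\qquad\text{on }\cA.
\end{equation}
In particular $C_J=C_{J^c}$ on $\cA$.

We let all these operators act on $U$ as derivations. They remain self-adjoint, \eqref{eqn:cut} continues to hold, and $C_{\{i\}}$ acts on $U$ as the scalar $rh_{\lambda_i}$.

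Boundary expressions of a divisor are parametrized by weightings of the complete graph on $[n]$; this point of view is developed in \cite{Fe13,CG26}. The operators $\Omega_{ij}$ supply such weightings.

\begin{prop}\label{prop:expression}
For every unit vector $u\in U$, we have
\[
\D=\sum_{J\in\cB}\bigl(\langle C_Ju,u\rangle-e_J\bigr)\,\delta_J.
\]
\end{prop}

\begin{proof}
Put $w_{ij}=\langle\Omega_{ij}u,u\rangle\in\R$. By \eqref{eqn:cut}, we have $\sum_{j\ne i}w_{ij}=rh_{\lambda_i}$ and $\sum_{i\in J,\,j\notin J}w_{ij}=\langle C_Ju,u\rangle$. Hence \eqref{eqn:psi} gives
\[
r\sum_ih_{\lambda_i}\psi_i=\sum_{i<j}w_{ij}(\psi_i+\psi_j)=\sum_{J\in\cB}\langle C_Ju,u\rangle\,\delta_J.
\]
Substitute this into Theorem~\ref{thm:c1}.
\end{proof}

\subsection{Orders of vanishing}
The uniformity of our results comes from the next estimate, in which neither $\g$ nor $l$ appears. The upper bound for $h_\nu$ is classical; compare \cite[Proposition 11.4]{Kac90}.

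\begin{lem}\label{lem:energy}
Let $\mu\in P_l$. If $V_\nu$ occurs in $W^\mu(d)$, then $|h_\nu-h_\mu|\le d$.
\end{lem}

\begin{proof}
The Sugawara operator
\[
L_0=\frac1{2\kappa}\sum_aX_a(0)^2+\frac1\kappa\sum_a\sum_{m>0}X_a(-m)X_a(m)
\]
acts on $W^\mu(d)$ as $h_\mu+d$. Its first term acts on $V_\nu$ as $h_\nu$. Its second term is positive semidefinite, because $W^\mu$ is unitary with $X_a(-m)$ adjoint to $X_a(m)$ \cite[Theorem 11.7]{Kac90}. Thus $h_\nu\le h_\mu+d$.

For the other inequality, note that $W^\mu(d)$ is a quotient of a direct sum of $\g$-modules $\g^{\otimes k}\otimes V_\mu$ with $k\le d$. Therefore $\mu-\nu$ is a sum of at most $d$ roots. Every root $\alpha$ satisfies $(\mu+\rho,\alpha)\le(\mu+\rho,\theta)\le l+h^\vee-1<\kappa$. Hence
\[
h_\mu-h_\nu=\frac{2(\mu+\rho,\mu-\nu)-|\mu-\nu|^2}{2\kappa}\le d.\qedhere
\]
\end{proof}

By Theorem~\ref{thm:gg}, $\D^{-1}$ is a line subbundle of $U\otimes\cO$. For $v\in U$, restricting the linear form $\langle\,\cdot\,,v\rangle$ to this subbundle gives a global section $s_v$ of $\D$.

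\begin{prop}\label{prop:order}
Let $J\in\cB$ and let $v\in U$ be an eigenvector of $C_J$ with eigenvalue $e_J+t$. If $s_v\ne0$, then $\ord_{\Delta_J}s_v\ge|t|$.
\end{prop}

\begin{proof}
Choose a point of $\Delta_J$ that lies on no other boundary divisor and on no other component of the divisor of $s_v$. Let $\sigma$ be a smoothing arc through this point, as in Theorem~\ref{thm:sewing}. Then $\ord_{\Delta_J}s_v$ equals the order of $\sigma^*s_v$ in $q$.

Let $\Phi_1,\dots,\Phi_r$ be the basis of Theorem~\ref{thm:sewing}, and let $\mu_p\in P_l$ be the weight used to construct $\Phi_p$. By the definition of $e_J$, we have $\sum_ph_{\mu_p}=e_J$. Using Theorem~\ref{thm:gg}, write $\Phi_p=\sum_dq^d\,\Phi_{p,d}$ with $\Phi_{p,d}\in\cA$.

The sewing formula shows that the form $\Phi_{p,d}$ on $V_J\otimes V_{J^c}$ factors, in its first argument, through the map
\[
V_J\to W^{\mu_p}(d)^*,\qquad v'\mapsto\varphi'(v'\otimes\,\cdot\,).
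\]
This map is $\g$-equivariant because $\varphi'$ is $\g$-invariant. So the component of $\Phi_{p,d}$ in $\cA_{J,\nu}$ vanishes unless $V_{\nu^*}$ occurs in $W^{\mu_p}(d)$. By Lemma~\ref{lem:energy}, $\Phi_{p,d}$ is a sum of eigenvectors of $C_J$ with eigenvalues in $[h_{\mu_p}-d,\,h_{\mu_p}+d]$.

It follows that the coefficient of $q^d$ in $\Phi_1\wedge\dots\wedge\Phi_r$ is a sum of eigenvectors of $C_J$ with eigenvalues in $[e_J-d,\,e_J+d]$. For $d<|t|$, this coefficient is orthogonal to $v$. Since $\Phi_1\wedge\dots\wedge\Phi_r$ generates $\sigma^*\D^{-1}$, the order of $\sigma^*s_v$ is that of the power series $\langle\Phi_1\wedge\dots\wedge\Phi_r,v\rangle$, which is at least $|t|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
Let $u\in U$ be a unit vector spanning the fiber of $\D^{-1}$ at $y$, and put
\begin{equation}\label{eqn:b}
b_J=b_J(y)=\langle C_Ju,u\rangle-e_J.
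\end{equation}
Then $\D=\sum_Jb_J\delta_J$ by Proposition~\ref{prop:expression}.

Fix $J$, and write $u=\sum_tu_t$, where $C_Ju_t=(e_J+t)u_t$. Then $b_J=\sum_tt\,\|u_t\|^2$ and $\sum_t\|u_t\|^2=1$. So there is a $t$ with $u_t\ne0$ and $|t|\ge|b_J|$. Let $s_J=s_{u_t}$. Since $\langle u,u_t\rangle=\|u_t\|^2\ne0$, this section does not vanish at $y$. By Proposition~\ref{prop:order}, $\ord_{\Delta_J}s_J\ge|t|\ge|b_J|$. \qed

\begin{eg}
Take $\g=\mathfrak{sl}_2$, $l=1$, $n=4$, and let every $\lambda_i$ be the fundamental weight. Then $r=1$, $\deg\D=1$ and all $e_J$ are zero. The space $U=\cA$ has dimension two, and each of $C_{\{1,2\}},C_{\{1,3\}},C_{\{1,4\}}$ has eigenvalues $0$ and $2/3$. At $y=\Delta_{\{1,2\}}$ the vector $u$ spans the kernel of $C_{\{1,2\}}$, and we obtain $\D=\frac12\delta_{\{1,3\}}+\frac12\delta_{\{1,4\}}$. The section $s_{\{1,3\}}$ comes from the eigenvalue $2/3$ and has a simple zero at $\Delta_{\{1,3\}}$.
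\end{eg}

\section{Consequences of the Main Theorem}\label{sec:cons}

\subsection{Degree on a boundary divisor}
We first record that a section vanishing to high order along a boundary divisor must also vanish along any F-curve of small degree that crosses it.

\begin{lem}\label{lem:F}
Let $F$ be an F-curve and let $K\in\cB$ be a union of two of its parts. For every nonzero section $s$ of a line bundle $L$ on $\M{n}$,
\[
\ord_{\Delta_K}s\le L\cdot F+\mult_Fs.
\]
\end{lem}

\begin{proof}
Put $k=\ord_{\Delta_K}s$ and $m=\mult_Fs$. Dividing $s$ by the $k$th power of the equation of $\Delta_K$ gives a section $s'$ of $L(-k\Delta_K)$. As $F\not\subseteq\Delta_K$, we have $\mult_Fs'=m$. The leading term of $s'$ along $F$ is thus a nonzero section of $L(-k\Delta_K)|_F\otimes\Sym^mN^\vee$, where $N$ is the normal bundle of $F$. Since $F$ is a transversal intersection of boundary divisors, \eqref{eqn:Fcurve} shows that $N^\vee$ is a direct sum of line bundles of degree $0$ or $1$. Hence $L\cdot F-k+m\ge0$.
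\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bd}]
The classes $D$ with $D+5(D\cdot\Gamma_I)\delta\in\Bd_n$ form a closed convex cone. So it suffices to treat a coinvariant divisor $\D$. Put $\varepsilon=\D\cdot\Gamma_I\ge0$. Choose $y\in\Delta_I$, and let $b_J$ and $s_J$ be given by Theorem~\ref{thm:key}. We will show that $b_J\ge-5\varepsilon$ for every $J\in\cB$.

\textbf{Step 1.} \emph{For all $J\in\cB$ and $x\in\Delta_I$, we have $\mult_xs_J\le\varepsilon$.}

The restriction of $s_J$ to $\Delta_I$ is nonzero, because $s_J(y)\ne0$. The variety $\Delta_I$ is smooth of dimension $n-4$. Intersecting the divisor of $s_J|_{\Delta_I}$ with $n-5$ general members of $|H|$ through $x$, we obtain
\[
\mult_xs_J\le\mult_x(s_J|_{\Delta_I})\le\D\cdot H^{n-5}\cdot\delta_I=\varepsilon.
\]

\textbf{Step 2.} \emph{We have $b_I=0$, and $|b_J|\le\varepsilon$ whenever $\Delta_J$ meets $\Delta_I$.}

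Since $s_I(y)\ne0$, we have $|b_I|\le\ord_{\Delta_I}s_I=0$. If $x\in\Delta_I\cap\Delta_J$, then $|b_J|\le\ord_{\Delta_J}s_J\le\mult_xs_J\le\varepsilon$ by Step 1.

\textbf{Step 3.} \emph{If $\Delta_J$ is disjoint from $\Delta_I$, then $b_J\ge-5\varepsilon$.}

Let $P_1,\dots,P_4$ be the nonempty sets in \eqref{eqn:parts}, let $F=F(P_1,P_2,P_3,P_4)$, and put $K=P_1\cup P_4$. The three boundary divisors of degree one on $F$ are $\Delta_I$, $\Delta_J$ and $\Delta_K$. By \eqref{eqn:Fcurve} and $b_I=0$,
\begin{equation}\label{eqn:step3}
b_J=\D\cdot F-b_K+\sum_{a:\ |P_a|\ge2}b_{P_a}.
\end{equation}
Each $P_a$ is contained in $I$ or in $I^c$, so Step 2 shows that the last sum is at least $-4\varepsilon$. The curve $F$ meets $\Delta_I$, so $\mult_Fs_K\le\varepsilon$ by Step 1. Therefore Lemma~\ref{lem:F} gives
\[
b_K\le\ord_{\Delta_K}s_K\le\D\cdot F+\varepsilon.
\]
Substituting both bounds into \eqref{eqn:step3}, we find $b_J\ge-5\varepsilon$.
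\end{proof}

\subsection{The nef cone}
Pairing Theorem~\ref{thm:bd} with Pixton's class $C_\cP$ produces a hyperplane that separates $D_\cP$ from all coinvariant divisors.

\begin{prop}\label{prop:separate}
Let $I$ be as in Lemma~\ref{lem:trivial}, let $H$ be very ample on $\M{12}$, and put $\gamma=C_\cP+55\,H^7\cdot\delta_I$. Then $D\cdot\gamma\ge0$ for every $D\in\CB_{12}$, whereas $D_\cP\cdot\gamma=-1$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:pixton}(2), $C_\cP$ is nonnegative on $\Bd_{12}$ and $C_\cP\cdot\delta=11$. For $D\in\CB_{12}$, Theorem~\ref{thm:bd} therefore gives
\[
0\le\bigl(D+5(D\cdot\Gamma_I)\delta\bigr)\cdot C_\cP=D\cdot\gamma.
\]
On the other hand, $D_\cP\cdot\Gamma_I=0$ by Lemma~\ref{lem:trivial}, so $D_\cP\cdot\gamma=D_\cP\cdot C_\cP=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
Let $\pi:\M{n}\to\M{12}$ be a projection, say the one remembering the first twelve points. It has a section $\iota$: for $n=12$ this is the identity, and for $n>12$ it attaches a fixed rational curve carrying $12,\dots,n$ at the last marked point. By \eqref{eqn:restrict}, $\iota^*\CB_n\subseteq\CB_{12}$. The class $\pi^*D_\cP$ is base point free by Theorem~\ref{thm:pixton}(1). It does not lie in $\CB_n$, since $\iota^*\pi^*D_\cP=D_\cP\notin\CB_{12}$ by Proposition~\ref{prop:separate}. As $\CB_n$ is closed, it contains no ample class sufficiently close to $\pi^*D_\cP$.
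\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:genus}]
Let $f:\M{g+n}\to\Mg$ attach a fixed pointed nodal cubic at each of $g$ of the marked points. By \cite[Theorem 0.7]{GKM02}, every nef line bundle on $\M{g+n}/S_g$ is the pullback of a nef line bundle on $\Mg$. Let $\pi:\M{g+n}\to\M{12}$ remember twelve of the other $n$ points. Then $\pi^*D_\cP$ is nef and $S_g$-invariant, so $\pi^*D_\cP=f^*D$ for some nef class $D$ on $\Mg$.

Let $\iota:\M{12}\to\Mg$ be the composition of $f$ with a section of $\pi$ as in the previous proof. This map attaches a fixed curve of genus $g$ at the last marked point. Hence $\iota^*\lambda=\iota^*\delta_{\mathrm{irr}}=0$, and by \eqref{eqn:restrict} the cone in the statement pulls back into $\CB_{12}$. Since $\iota^*D=D_\cP$, that cone contains neither $D$ nor any nearby ample class.
\end{proof}

\subsection{Contractions}
To prove Theorem~\ref{thm:curve}, we replace Lemma~\ref{lem:F} by a cruder estimate valid on any curve. It is obtained by differentiating the section, a familiar device in the study of local positivity (cf.\ \cite{EKL95}).

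\begin{lem}\label{lem:spread}
Let $Z$ be a connected reduced curve in a smooth projective variety $X$. There is a constant $c$ with the following property. If $L$ is a nef line bundle on $X$ and $s$ is a section of $L$ that is nonzero at some point of $Z$, then $\mult_xs\le c\,(L\cdot Z)$ for all $x\in Z$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a component of $Z$, with normalization $\nu:\tilde\Gamma\to X$. Choose a line bundle $N$ on $\tilde\Gamma$, of degree $a\ge0$, such that $\nu^*T_X\otimes N$ is globally generated. We may use the same $a$ for all components. Then $\nu^*\Sym^m\Omega_X$ is a subbundle of a direct sum of copies of $N^{\otimes m}$, for every $m\ge0$.

Put $m=\mult_\Gamma s$. The degree $m$ Taylor term of $s$ defines a nonzero section of $\nu^*(L\otimes\Sym^m\Omega_X)$. In local coordinates, its entries are the partial derivatives of $s$ of order $m$, up to constants. So it vanishes to order at least $\mult_xs-m$ at every point above $x\in\Gamma$. Projecting to a suitable copy of $N^{\otimes m}$, we obtain $\mult_xs-m\le L\cdot\Gamma+ma$. Consequently
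\[
\mult_xs\le L\cdot\Gamma+(a+1)\mult_{x'}s\qquad\text{for all }x,x'\in\Gamma.
\]
Now join $x\in Z$ to a point where $s$ is nonzero by a chain of distinct components. If $Z$ has $k$ components, iterating this inequality proves the lemma with $c=(a+1)^{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
We may assume that $Z$ is reduced. Let $\cB(Z)\subseteq\cB$ index the boundary divisors that meet $Z$, and let $c$ be given by Lemma~\ref{lem:spread}. Apply Theorem~\ref{thm:key} to a coinvariant divisor $\D$ and a point $y\in Z$. For $J\in\cB(Z)$ and $x\in Z\cap\Delta_J$, we get
\[
|b_J|\le\ord_{\Delta_J}s_J\le\mult_xs_J\le c\,(\D\cdot Z).
\]
Let $\gamma$ be any class of real $1$-cycles with $\gamma\cdot\delta_J=0$ for all $J\notin\cB(Z)$. Then
\[
|\D\cdot\gamma|\le c'\,(\D\cdot Z),\qquad\text{where }c'=c\sum_{J\in\cB(Z)}|\gamma\cdot\delta_J|.
\]
The constant $c'$ does not depend on $\D$, so this pair of linear inequalities holds on all of $\CB_n$. Thus, if $D\in\CB_n$ and $D\cdot Z=0$, then $D\cdot\gamma=0$ for every such $\gamma$. By duality, $D$ lies in the span of the $\delta_J$ with $J\notin\cB(Z)$.
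\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $Z$ and $Z'$ be irreducible curves with $\cB(Z)=\cB(Z')$. If $D\in\CB_n$ and $D\cdot Z=0$, then Theorem~\ref{thm:curve} expresses $D$ in terms of divisors disjoint from $Z'$, so $D\cdot Z'=0$. This proves the first assertion. Since $\cB$ has finitely many subsets, there are finitely many possibilities for the set of irreducible curves of $D$-degree zero. A contraction is determined by the curves it contracts \cite[Proposition 1.14]{Deb01}, and the second assertion follows.
\end{proof}

The contractions in \cite{Cho24} are shown to be projective by descending sums of coinvariant divisors. The next corollary gives a projective contraction for which no such argument is possible.

\begin{cor}\label{cor:pixtoncontraction}
Let $f:\M{12}\to X$ be the contraction defined by $D_\cP$. No nonzero class in $\CB_{12}$ is pulled back from $X$.
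\end{cor}

\begin{proof}
Suppose that $D\in\CB_{12}$ is a pullback along $f$. Since $D_\cP$ is the pullback of an ample class, $D_\cP-tD$ is nef for small $t>0$. The class $D$ is also nef, and $D_\cP$ is extremal, so $D$ is a nonnegative multiple of $D_\cP$. By Theorem~\ref{thm:nef}, $D=0$.
\end{proof}

\section{Further Discussion}\label{sec:discussion}

\subsection{The range $6\le n\le11$}
The number $12$ enters only through Pixton's example. Theorem~\ref{thm:bd} excludes from $\CB_n$ every nef class that is trivial on a boundary divisor and is not an effective sum of boundary divisors. For $n\le8$ there are no such classes, since every F-nef class then lies in $\Bd_n$ (see \cite{FM25}). Theorem~\ref{thm:curve} gives a second test, but we do not know a nef class with $n\le11$ that fails it.

\subsection{Positivity and finite generation}
The proof of Theorem~\ref{thm:bd} shows that the coefficients $b_J(y)$ in \eqref{eqn:b} are all nonnegative when $y$ lies on a boundary divisor on which $\D$ is trivial. This suggests a refinement of Fedorchuk's question.

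\begin{qes}\label{qes:positive}
Is $b_J(y)\ge0$ for every coinvariant divisor, every $J\in\cB$ and every $y\in\M{n}$?
\end{qes}

By Theorem~\ref{thm:key}, $b_J(y)=0$ whenever $y\in\Delta_J$. A positive answer would therefore give, for each point $y$, an effective boundary representative of $\D$ whose support avoids $y$. Every coinvariant divisor would then be semiample in every characteristic.

Fakhruddin also asked whether the closed cone generated by the coinvariant divisors of a fixed Lie algebra is finitely generated \cite[Question 7.1]{Fak12}. Corollary~\ref{cor:finite} proves the finiteness of contractions that a positive answer would imply, and does so for all Lie algebras at once. Whether the cones themselves are polyhedral remains open.

\begin{thebibliography}{AGSS12}

\bibitem[Ale26]{Ale26} V.~Alexeev, \emph{The F-conjecture is false}, arXiv:2612.44920.

\bibitem[AGS14]{AGS14} V.~Alexeev, A.~Gibney and D.~Swinarski, \emph{Higher-level $\mathfrak{sl}_2$ conformal blocks divisors on $\overline{M}_{0,n}$}, Proc. Edinb. Math. Soc. (2) \textbf{57} (2014), 7--30.

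\bibitem[AGSS12]{AGSS12} M.~Arap, A.~Gibney, J.~Stankewicz and D.~Swinarski, \emph{$\mathfrak{sl}_n$ level 1 conformal blocks divisors on $\overline{M}_{0,n}$}, Int. Math. Res. Not. (2012); arXiv:1009.4664.

\bibitem[CG26]{CG26} I.~Cavey and D.~Genlik, \emph{Polytopes of effective boundary expressions of divisors on $\overline{M}_{0,n}$}, arXiv:2608.18533.

\bibitem[Cho24]{Cho24} D.~Choi, \emph{Line bundles on contractions of $\overline{\mathrm{M}}_{0,n}$ via coinvariant divisors}, arXiv preprint, 2024.

\bibitem[DGT24]{DGT24} C.~Damiolini, A.~Gibney and N.~Tarasca, \emph{On factorization and vector bundles of conformal blocks from vertex algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{57} (2024); arXiv:1909.04683.

\bibitem[Deb01]{Deb01} O.~Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer, 2001.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

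\bibitem[Fak12]{Fak12} N.~Fakhruddin, \emph{Chern classes of conformal blocks}, in: Compact moduli spaces and vector bundles, Contemp. Math. \textbf{564}, Amer. Math. Soc., 2012, 145--176. Questions are numbered as in arXiv:0904.2918.

\bibitem[Fe13]{Fe13} M.~Fedorchuk, \emph{New nef divisors on $\overline{M}_{0,n}$}, arXiv:1308.5993.

\bibitem[FM25]{FM25} M.~Fedorchuk and A.~Mellit, \emph{Symmetric and non-symmetric F-conjectures are equivalent}, arXiv:2507.12434.

\bibitem[GG12]{GG12} N.~Giansiracusa and A.~Gibney, \emph{The cone of type A, level 1, conformal blocks divisors}, Adv. Math. \textbf{231} (2012), 798--814.

\bibitem[GKM02]{GKM02} A.~Gibney, S.~Keel and I.~Morrison, \emph{Towards the ample cone of $\overline{M}_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002), 273--294.

\bibitem[Kac90]{Kac90} V.~Kac, \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

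\bibitem[Ke92]{Ke92} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992), 545--574.

\bibitem[KM13]{KM13} S.~Keel and J.~McKernan, \emph{Contractible extremal rays on $\overline{M}_{0,n}$}, in: Handbook of moduli, Vol.~II, International Press, 2013, 115--130.

\bibitem[MOP15]{MOP15} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{The first Chern class of the Verlinde bundles}, in: String-Math 2012, Proc. Sympos. Pure Math. \textbf{90}, Amer. Math. Soc., 2015.

\bibitem[Pix13]{Pix13} A.~Pixton, \emph{A nonboundary nef divisor on $\overline{M}_{0,12}$}, Geom. Topol. \textbf{17} (2013), 1317--1324. Sections are numbered as in arXiv:1112.5512.

\bibitem[Swi11]{Swi11} D.~Swinarski, \emph{$\mathfrak{sl}_2$ conformal block divisors and the nef cone of $\overline{M}_{0,n}$}, arXiv:1107.5331.

\bibitem[TUY89]{TUY89} A.~Tsuchiya, K.~Ueno and Y.~Yamada, \emph{Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. \textbf{19} (1989), 459--566.

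\end{thebibliography}

\end{document}
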